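\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\KK}{\mathbb K}
\newcommand{\TT}{\mathbb T}\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathcal A}\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}\newcommand{\E}{\mathcal E}
\newcommand{\bmu}{\boldsymbol\mu}\newcommand{\fn}{\mathfrak n}
\newcommand{\fN}{\mathfrak N}\newcommand{\fgl}{\mathfrak{gl}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Fr}{Fr}
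\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\lt}{lt}

\begin{document}

\title[The integral shuffle algebra of the plane]
{The integral shuffle algebra of the plane and $K$-theory of Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we compute the $K$-theoretic Hall algebra of $\CC^2$ over
$\ZZ[q_1^{\pm1},q_2^{\pm1}]$, without localization. We show that it embeds into
the shuffle algebra, describe the image by divisibility conditions, and give an
explicit PBW basis. This solves a problem of Negu\c t. We then prove that this
algebra consists of exactly those Feigin--Tsymbaliuk shuffle operators which
preserve the non-localized equivariant $K$-groups of Hilbert schemes of points.
Finally, we deduce that the $K$-groups of quasi-BPS categories of $\CC^3$ are
free, as conjectured by P\u adurariu and Toda.
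\end{abstract}

\maketitle

\section{Introduction}

The torus $\TT=\CC^*\times\CC^*$ acts on the Hilbert scheme $\Hilb_n$ of $n$
points on $\CC^2$. Put $R=K^\TT(\mathrm{pt})=\ZZ[q_1^{\pm1},q_2^{\pm1}]$,
$\FF=\operatorname{Frac}R$ and $L=\bigoplus_nK^\TT(\Hilb_n)$. Feigin and
Tsymbaliuk~\cite{FT} made the Ding--Iohara and shuffle algebras act on
$M=L\otimes_R\FF$, and identified $M$ with a Fock space. The same operators were
found by Schiffmann and Vasserot~\cite{SV}. These results are proved over $\FF$,
and it is natural to ask what happens over $R$.

Operators without denominators come from the \textit{$K$-theoretic Hall algebra}
$\A$, the sum of the equivariant $K$-groups of the stacks of commuting pairs of
matrices. The algebra $\A\otimes\FF$ is the shuffle algebra. To describe $\A$
itself is Problem~1.3 of Negu\c t~\cite{N2}, who solved the variant in which one
of the matrices is nilpotent (see~\cite{JN} for other quivers). Necessary
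conditions for a shuffle element to be integral were found in~\cite{Wa,Zh}.
P\u adurariu and Toda~\cite{PT} conjectured that certain summands of $\A$, the
$K$-groups of quasi-BPS categories, are free. They proved this modulo torsion in
the coprime case. Zhou and Zhu~\cite{ZZ} recently showed that $\A$ is a tensor
product of such summands, which leaves the summands to be computed. In cohomology
with rational coefficients, freeness is a theorem of Davison~\cite{Da}.

In this paper we determine $\A$. It is a free $R$-module with a basis of ordered
products of explicit elements $h_{n,d}$, and it is cut out of the ring of
symmetric Laurent polynomials by explicit divisibility conditions
(Theorem~\ref{main}). We also obtain the best possible integral form of the
shuffle action of~\cite{FT}: an element of the shuffle algebra preserves $L$ if
and only if it lies in $\A$ (Theorem~\ref{action}). This concerns the raising
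operators. The lowering operators of~\cite{FT} do not preserve $L$, and we do not
study their integral forms.

Negu\c t's theorem determines $\A$ unless $q_1$ and $q_2$ are both roots of
unity, so the whole difficulty is to prove that $\A$ is flat over $R$. For this
we make $q_2$ a root of unity and filter $\A$ by the number of eigenvalues of one
matrix. The associated graded algebra is controlled by a Frobenius map, which we
compute. The map is a cyclic power in the sense of Atiyah~\cite{At} followed by a
specialization. Lonergan~\cite{Lo} used a construction of this kind for Coulomb
branches.

In Section~\ref{s2}, we recall the algebras and state the main theorem. In
Section~\ref{s3}, we construct the filtration and the Frobenius map. In
Section~\ref{s4}, we compute this map. In Section~\ref{s5}, we prove the main
theorem. In Section~\ref{s6}, we turn to Hilbert schemes. Finally, in
Section~\ref{s7}, we deduce the conjecture of~\cite{PT}.

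\section{Shuffle and Hall algebras}\label{s2}

All varieties are complex, and $K$-groups are Grothendieck groups of coherent
sheaves, with integer coefficients. Our normalizations are those of~\cite{N2}.

\subsection{Shuffle algebra}
Let $V_n=R[z_1^{\pm1},\dots,z_n^{\pm1}]^{\mathfrak S_n}$ and $V=\bigoplus_nV_n$.
Let $\Sym$ be the sum over all permutations of the variables. The product on $V$
is
\begin{gather*}
f*f'=\Sym\Big[\frac{f(z_1,\dots,z_n)f'(z_{n+1},\dots,z_{n+n'})}{n!\,n'!}
\prod_{i\le n<j}\zeta(z_i/z_j)\Big],\\
\zeta(x)=\frac{(1-q_1x)(1-q_2x)(1-q_1q_2/x)}{1-x}.
\end{gather*}
Let $\mathcal S\subset V\otimes\FF$ be the $\FF$-subalgebra generated by $V_1$.
For $n\ge1$ and $d\in\ZZ$, put $g=\gcd(n,d)$, $a=n/g$ and
\begin{multline}\label{pnd}
p_{n,d}=\frac{(q_1-1)^n(q_2-1)^n}{(q_1^g-1)(q_2^g-1)}\Sym\Bigg[
\frac{\prod_{i=1}^nz_i^{\lfloor id/n\rfloor-\lfloor(i-1)d/n\rfloor}}
{\prod_{i=1}^{n-1}(1-q_1q_2z_{i+1}/z_i)}\\
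\times\sum_{s=0}^{g-1}\prod_{u=g-s}^{g-1}\frac{q_1q_2z_{au+1}}{z_{au}}
\prod_{i<j}\zeta(z_i/z_j)\Bigg].
\end{multline}
The \textit{slope} of $(n,d)$ is $d/n$. An \textit{ordered product} of elements
indexed by such pairs is a product with weakly increasing slopes, taken up to
permutations of factors of equal slope.

\begin{theorem}[\cite{N1}; see \cite{N2}, Section 4]\label{known1}
(a) The $p_{n,d}$ lie in $\mathcal S$, and those of equal slope commute. Their
ordered products form an $\FF$-basis of $\mathcal S$.

(b) For $0<i<n$, the degree of $p_{n,d}$ in $z_1,\dots,z_i$ is less than
$id/n+i(n-i)$.

(c) The $\FF$-subalgebra generated by the $p_{n,0}$ contains every
$f(z_1,\dots,z_n)\in\mathcal S$ which is homogeneous of degree $0$ and has degree
at most $i(n-i)$ in $z_1,\dots,z_i$ for all $i$.
\end{theorem}

Put $P_{n,d}=(q_2^g-1)p_{n,d}$. For coprime $a\geq1$ and $b$, define $h_{ag,bg}$
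and $H_{ag,bg}$ by
\[
1+\sum_{g\ge1}h_{ag,bg}u^g=\exp\sum_{g\ge1}\frac{p_{ag,bg}}gu^g,\qquad
1+\sum_{g\ge1}H_{ag,bg}u^g=\exp\sum_{g\ge1}\frac{P_{ag,bg}}gu^g.
\]
Our $P,H$ are called $\bar P,\bar H$ in~\cite{N2}. Let $\U$ be the $R$-span of
the ordered products of the $h_{n,d}$. By Theorem~\ref{known1}(a), it is free on
these products. Note that $p_{n,d}$, $h_{n,d}$ and $\U$ are invariant under
$q_1\leftrightarrow q_2$.

For a partition $\lambda$ of $n$ and $f\in V_n$, let $\varphi_\lambda(f)$ be the
value of $f$ at the $n$ variables $x_iq_2^a$, $0\le a<\lambda_i$. Put
\[
D_\lambda=\prod_{i\le j}\prod_{a=1}^{\lambda_i-1}\prod_{b=0}^{\lambda_j-1}
\Big(1-q_1q_2^{a-b}\frac{x_i}{x_j}\Big)\cdot
\prod_{i<j}\prod_{a=0}^{\lambda_i-2}\prod_{b=0}^{\lambda_j-1}
\Big(1-q_1q_2^{b-a}\frac{x_j}{x_i}\Big).
\]
Define $\varphi'_\lambda$ and $D'_\lambda$ by exchanging $q_1$ and $q_2$.

\subsection{Hall algebras}
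Let $C_n=\{(X,Y)\in\fgl_n^2:[X,Y]=0\}$. The torus $\TT=\TT_1\times\TT_2$ scales
$X$ and $Y$, so that their entries are functions of weights $q_1$ and $q_2$. Put
$\A_n=K^{\TT\times GL_n}(C_n)$ and $\A=\bigoplus_n\A_n$.

The Hall product~\cite{SV} is defined as follows. Pull a class back from
$C_n\times C_{n'}$ to the space of block triangular pairs with commuting diagonal
blocks, the first block being the subspace. Tensor it with the Koszul complex of
the off-diagonal block of $[X,Y]$, and induce from the parabolic subgroup to
$GL_{n+n'}$. The direct image to $\fgl_n^2$, whose $K$-group is $V_n$, gives an
algebra homomorphism $\iota:\A\to V$.

Requiring $Y$ to be nilpotent, we get an algebra $\N=\bigoplus_n\N_n$ with a
homomorphism $\N\to\A$.

\begin{theorem}[\cite{N2}, Theorem 1.4 and Lemma 1.6]\label{known2}
The map $\N\to V$ is injective. Its image consists of all $f$ such that
$\varphi_\lambda(f)$ is divisible by
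$D_\lambda\prod_i\prod_{k=1}^{\lambda_i}(1-q_2^k)$ for every $\lambda$. The
ordered products of the $H_{n,d}$ form an $R$-basis of this image.
\end{theorem}

The injectivity goes back to~\cite{VV}. We identify $\N$ with its image. Here is
our main result.

\begin{theorem}\label{main}
The homomorphism $\iota:\A\to V$ is injective, and its image is $\U$. Thus the
ordered products of the $h_{n,d}$ form an $R$-basis of $\A$. A polynomial
$f\in V_n$ lies in the image if and only if, for every partition $\lambda$ of
$n$,
\begin{equation}\label{cond}
D_\lambda\ \text{divides}\ \varphi_\lambda(f)\quad\text{and}\quad
D'_\lambda\ \text{divides}\ \varphi'_\lambda(f)\quad\text{in }R[x_1^{\pm1},x_2^{\pm1},\dots].
\end{equation}
\end{theorem}

\subsection{Reduction to flatness}
Let $R_i$ be obtained from $R$ by inverting all $1-q_i^k$, $k\geq1$. Since $R$
is factorial, $R=R_1\cap R_2$. We will often use the following fact: if a variety
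carries an invertible function of weight $w$, then $1-w$ kills its equivariant
$K$-group.

\begin{lemma}\label{reduction}
For $i=1,2$, the map $\iota$ induces an isomorphism
$\A\otimes R_i\to\U\otimes R_i$. We have $\iota(\A)\subset\U\subset V$, and $\U$
is defined in $V$ by~\eqref{cond}. If $\A$ is flat over $R$, then
Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
Where $Y$ is not nilpotent, some coefficient of its characteristic polynomial is
nonzero, and it has weight $q_2^k$ with $k\ge1$. So
$\N\otimes R_2\to\A\otimes R_2$ is onto. It is injective by
Theorem~\ref{known2}.

Let $\Lambda$ be the ring of symmetric functions over $\ZZ$. The substitution
$p_g\mapsto(q_2^g-1)p_g$ is an automorphism of $\Lambda\otimes R_2$. This follows
from the Cauchy formula, since $s_\nu(1,q_2,q_2^2,\dots)\in R_2$~\cite[I.3]{Ma}.
Applying it in each slope gives $\N\otimes R_2=\U\otimes R_2$. The case $i=1$ is
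symmetric.

Since $\U$ and $V$ are free, each is the intersection of its two localizations.
This gives the inclusions. By Theorem~\ref{known2}, an element $f\in V$ lies in
$\U\otimes R_2$ if and only if every $\varphi_\lambda(f)$ is divisible by
$D_\lambda$ over $R_2$. This is the same as divisibility over $R$, because
$D_\lambda$ is coprime to all $1-q_2^k$. Hence $\U$ is defined by~\eqref{cond}.

Finally, if $\A$ is flat, tensoring it with the exact sequence
$0\to R\to R_1\oplus R_2\to R_1\otimes_RR_2$ shows that $\A\to\U$ is bijective.
\end{proof}

\section{Construction of classes at a root of unity}\label{s3}

\subsection{Families}\label{families}
Let $B_n$ be the space of monic polynomials of degree $n$ in a variable $y$. We
map $C_n$ to $B_n$ by the characteristic polynomial of $Y$. A \textit{base} is a
$\TT_2$-stable open subset $P$ of an affine $\TT_2$-variety, with an equivariant
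map $P\to B_n$. Put
\[
G(P)=K^{\TT\times GL_n}(C_n\times_{B_n}P),
\]
so that $G(B_n)=\A_n$ and $G(\{y^n\})=\N_n$. These groups have the following
standard properties.

(i) There are direct images for finite maps of bases. For $P'\subset P$ closed,
the sequence $G(P')\to G(P)\to G(P\setminus P')\to0$ is exact.

(ii) For a function $\delta$ of weight $w$ on $P$, its Koszul complex defines a
map $\delta^!:G(P)\to G(\{\delta=0\})$. Composing it with the direct image, in
either order, gives multiplication by $1-w$.

(iii) The definition of the Hall product gives a map
$G(P)\otimes G(P')\to G(P\times P')$, where $P\times P'$ maps to $B_{n+n'}$ by
multiplying polynomials. It commutes with the maps in (i) and (ii).

(iv) Over the open part of $P\times P'$ where the two polynomials are coprime, a
commuting pair splits canonically into a direct sum, and the two summands have no
$\Hom$ or $\operatorname{Ext}$ between them. There the stack of pairs is the
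product of the two stacks, and the Hall product is the external tensor product.

\subsection{Strata}\label{strata}
Fix $\ell\ge1$, and let $\bmu_\ell\subset\TT_2$ be the group of $\ell$th roots of
unity. The fixed locus $B_n^{\bmu_\ell}$ is the union of the strata
\[
Z=\Big\{y^{n_0}\prod_{j=1}^r(y^\ell-s_j^\ell)^{m_j}:s\in U\Big\},\qquad
U=\{s\in(\CC^*)^r:\ s_j^\ell\text{ are distinct}\}.
\]
Here $Z=U/\Gamma$, where $\Gamma$ is generated by $\bmu_\ell^r$ and the
permutations preserving $(m_1,\dots,m_r)$. This group acts freely on $U$. The
strata with at most $r$ factors form a closed subset $B_{\le r}$, and
$B_{\le r}\setminus B_{\le r-1}$ is the disjoint union of those with $r$ factors.

Let $\fN_m$ be the stack of commuting pairs of size $m$ with $Y$ nilpotent. On the
generalized eigenspace of $Y$ with eigenvalue $c\neq0$, write $Y=c(1+Y')$. By
(iv), the stack of pairs over $Z$ is then
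\[
\Big(U\times\fN_{n_0}\times\prod_j\fN_{m_j}^{\,\ell}\Big)\Big/\Gamma,
\]
and $\TT_2$ acts only on the first two factors.

Cut this stack into finitely many locally closed \textit{pieces} by fixing the
Jordan type of $Y$ at each root, up to $\Gamma$. Let $\Gamma''\subset\Gamma$ be
the stabilizer of this assignment of types. Let $J$ be the reductive part of the
centralizer of $Y$; it is a product of groups indexed by the roots. On a piece,
$X$ ranges over a vector space. Neither this vector space nor the unipotent
radical of the centralizer affects the $K$-group. So the $K$-group of the piece
is
\begin{equation}\label{piece}
K^{\TT\times(J\rtimes\Gamma'')}(U).
\end{equation}
Jordan stratifications of this kind are also used in~\cite{ZZ}.

\begin{lemma}\label{fg}
The $V_n$-module $\A_n$ is finitely generated.
\end{lemma}

\begin{proof}
Take $\ell=1$, so that the pieces cover the whole stack. The set $U$ is open in a
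representation of $\TT\times(J\rtimes\Gamma'')$. Hence~\eqref{piece} is a
quotient of the representation ring of this group. The group embeds into
$\TT\times GL_n$ through the tautological bundle, so its representation ring is
finite over $V_n$ by~\cite{Se}.
\end{proof}

\subsection{The filtration}
Until the end of Section~\ref{s5}, fix a maximal ideal
$\fn\subset\ZZ[q_2^{\pm1}]$. Let $\ell$ be the order of $q_2$ in its finite
residue field, and put
\[
\pi=1-q_2^\ell,\qquad
\kk=\big(\ZZ[q_2^{\pm1}]_\fn/\pi\big)[q_1^{\pm1}].
\]
If $\ell\nmid e$, then $1-q_2^e$ is invertible in $\ZZ[q_2^{\pm1}]_\fn$. So $\pi$
is a unit times the $\ell$th cyclotomic polynomial. Therefore $\kk$ is a domain of
characteristic $0$, in which $q_2$ is a primitive $\ell$th root of unity. Let
$\KK$ be its fraction field. The subscripts $\kk$ and $\KK$ denote extension of
scalars from $R$.

\begin{lemma}\label{vanish}
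If $\bmu_\ell$ has no fixed point on a base $P$, then $G(P)_\kk=0$.
\end{lemma}

\begin{proof}
At every point of $P$, some function of weight $q_2^e$ with $\ell\nmid e$ is
nonzero. Where this function is invertible, $1-q_2^e$ kills $G$. Now use (i) and
Noetherian induction.
\end{proof}

Let $\A_{\le r}\subset\A_\kk$ be the sum over $n$ of the images of
$G(B_{\le r})_\kk$. By Lemma~\ref{vanish} and (iii), this is an exhaustive algebra
filtration, finite for each $n$. Let $\gr=\bigoplus_r\gr_r$ be the associated
graded algebra. Then $\gr_0$ is a quotient of $\N_\kk$. In general $\gr_r$ is a
quotient of the sum of the groups $G(Z)_\kk$ over the strata with $r$ factors.

\subsection{Divided powers}
Let $Z_m=\{(y^\ell-t)^m:t\in\CC^*\}$. The coordinate $t$ has weight $q_2^\ell$.
Let $\F$ be an equivariant sheaf over $Z_m$. Restrict $\F^{\boxtimes r}$ to the
part of $Z_m^r$ with distinct coordinates, and descend it along the free action
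of $\mathfrak S_r$. By (iv) we get a sheaf over a stratum with $r$ factors, and
hence a class $\F^{[r]}\in\gr_r$. This class is central in $\gr$, again by (iv).
Put $E_\F(u)=\sum_{r\ge0}\F^{[r]}u^r$.

\begin{lemma}\label{divided}
This construction extends to series $E_\gamma(u)=\sum_r\gamma^{[r]}u^r$ with
central coefficients, defined for all $\gamma\in G(Z_m)_\kk$, such that
\[
E_{\gamma+\gamma'}=E_\gamma E_{\gamma'},\qquad
E_\gamma(u)E_\gamma(v)=E_\gamma(u+v),\qquad
E_{c\gamma}(u)=E_\gamma(cu)\quad(c\in\kk).
\]
\end{lemma}

\begin{proof}
A subsheaf $\F'\subset\F$ gives a filtration of $\F^{\boxtimes r}$. Its quotients
are induced from $\F'^{\boxtimes i}\boxtimes(\F/\F')^{\boxtimes(r-i)}$. Hence
$E_\F=E_{\F'}E_{\F/\F'}$, and $E$ is defined on $G(Z_m)$.

The $\mathfrak S_i\times\mathfrak S_j$-invariant polynomials in
$t_1,\dots,t_{i+j}$ form a free module of rank $\binom{i+j}i$ over the symmetric
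ones. The weights of a homogeneous basis are powers of $q_2^\ell$, so they equal
$1$ in $\kk$. By the projection formula,
$\F^{[i]}\F^{[j]}=\binom{i+j}i\F^{[i+j]}$. This is the second identity for
sheaves, and it extends to classes by the first one.

The third identity is clear for monomials $c$, and follows for all $c\in R$ from
the first two. It shows that $E$ passes to $G(Z_m)_\kk$.
\end{proof}

For $\alpha\in G(Z_m)_\kk$ and $\beta\in G(Z_{m'})_\kk$, put
\[
\alpha\circ\beta=\delta^!(\alpha*\beta)\in G(Z_{m+m'})_\kk,\qquad\delta=t-t'.
\]

\begin{lemma}\label{products}
If $m,m',r\ge1$, then $(\alpha\circ\beta)^{[r]}=0$.
\end{lemma}

\begin{proof}
The group $G(Z_m\times Z_{m'})$ is spanned by sheaves killed by $\delta$ and
sheaves without $\delta$-torsion. On the former, $\delta^!$ is multiplication by
$\pi$. By Lemma~\ref{divided}, it remains to prove that $(\F/\delta\F)^{[r]}=0$
when $\F$ has no $\delta$-torsion.

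Consider the base $\mathbb A^{2r}$, with the finite map
\[
(t_i,t_i')_{i\le r}\longmapsto\prod_i(y^\ell-t_i)^m(y^\ell-t'_i)^{m'}.
\]
Let $W\subset\mathbb A^{2r}$ be the open set where all coordinates are nonzero
and the $r$ sets $\{t_i,t_i'\}$ are pairwise disjoint. By (iv),
$\F^{\boxtimes r}$ is an $\mathfrak S_r$-equivariant sheaf over $W$. Extend it to
an equivariant coherent sheaf $\E$ over $\mathbb A^{2r}$.

Take the Koszul complex of the functions $t_i-t_i'$ on $\E$, push it to the
commuting variety, and pass to $\mathfrak S_r$-invariants. The homology is
supported over $B_{\le r}$. Over $W$ the functions form a regular sequence, so
the class of this complex in $\gr_r$ is $(\F/\delta\F)^{[r]}$.

On the other hand, its class in $\A$ is the invariant part of
$\sum_i(-q_2^\ell)^i[\Lambda^i\CC^r\otimes\E]$, where $\CC^r$ is the permutation
representation. Since $\CC^r$ has a trivial summand, this class is divisible by
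$\pi$.
\end{proof}

\subsection{The Frobenius map}
The stabilizer of $t=1$ is $\TT_1\times\bmu_\ell$. So $G(Z_m)$ is the
$\TT_1\times\bmu_\ell$-equivariant $K$-group of $\fN_m^{\,\ell}$, where
$\bmu_\ell$ permutes the factors cyclically. A class induced from a proper
subgroup $\bmu_e$ is killed by $1-q_2^e$, and so it vanishes in $G(Z_m)_\kk$.

For a bounded complex $\F$ on $\fN_m$, let $\Nm(\F)\in G(Z_m)_\kk$ be the class
of $\F^{\boxtimes\ell}$. A subcomplex $\F'$ gives a filtration of
$\F^{\boxtimes\ell}$. Its quotients are $\F'^{\boxtimes\ell}$,
$(\F/\F')^{\boxtimes\ell}$, and induced objects. A shift of $\F$ multiplies
$\Nm(\F)$ by $(-1)^\ell$ and by the sign character of the cyclic action. That
character equals $(-1)^{\ell-1}$ in $\kk$. We therefore get an additive map
\[
\Nm:\N_m\to G(Z_m)_\kk.
\]
It is semilinear for the homomorphism $\psi:R\to\kk$ with $\psi(q_1)=q_1^\ell$
and $\psi(q_2)=1$. By (iv), the Hall correspondence over $t=t'=1$ is the $\ell$th
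power of the one for $\fN_m$ and $\fN_{m'}$. So the K\"unneth formula gives
\begin{equation}\label{mult}
\Nm(\alpha*\beta)=\Nm(\alpha)\circ\Nm(\beta).
\end{equation}

Next, extend a class from $Z_m$ to its closure $\overline Z_m=\mathbb A^1$ and
apply $t^!$. By (i) and (ii), the result does not depend on the extension modulo
$\pi$. This defines $\spe:G(Z_m)_\kk\to(\N_{\ell m})_\kk$. It takes $\circ$ to
$*$, by (iii) and the equality $t^!\delta^!=t^!t'^!$. We obtain a
$\psi$-semilinear ring homomorphism
\[
\Fr=\spe\circ\Nm:\N\to\N_\kk.
\]
By (ii), for $m\ge1$,
\begin{equation}\label{dies}
\text{the image of $\Fr(\N_m)$ in $\A_\kk$ is zero.}
\end{equation}

\begin{proposition}\label{generate}
The $\kk$-algebra $\gr$ is generated by $\gr_0$ and the elements
$\Nm(H_{n,d})^{[r]}$.
\end{proposition}

\begin{proof}
Consider a piece over a stratum $Z$, and decompose the sheaves in~\eqref{piece}
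into $J$-isotypic components. An irreducible representation $\rho$ of $J$
attaches to each root a \textit{label}: a Jordan type together with an
irreducible representation of its reductive centralizer. Let
$\Gamma'\subset\Gamma''$ be the stabilizer of the labels. It acts on $\rho$ by
permuting tensor factors. So~\eqref{piece} is spanned by the direct images of
$\E\otimes\rho$, where $\E$ is a $\TT$-equivariant sheaf on $U/\Gamma'$.

Suppose that the labels are not constant on some $\bmu_\ell$-orbit of roots. Then
$\bmu_\ell$ has no fixed point on $U/\Gamma'$, and the class vanishes over $\kk$
by Lemma~\ref{vanish}.

Otherwise $\Gamma'=\bmu_\ell^r\rtimes\prod_i\mathfrak S_{r_i}$, where $r_i$ is
the number of nonzero orbits with the $i$th label. Then $U/\Gamma'$ is open in a
product of spaces of monic polynomials in $t=s^\ell$. So we may take
$\E=\mathcal O$. The $i$th label defines a vector bundle on a Jordan stratum of
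some $\fN_m$. Extend it to a sheaf $\F_i$ on the closure of that stratum. Define
$\F_0$ in the same way from the label of the root $0$. The product
$\F_0\prod_i\Nm(\F_i)^{[r_i]}$ is represented over $Z$ by a sheaf supported on
the closure of our piece, which restricts to our class on the piece.

By induction on the pieces, $\gr$ is generated by $\gr_0$ and all
$\Nm(\gamma)^{[r]}$. By Theorem~\ref{known2}, $\N_n$ is spanned by the $H_{n,d}$
and by products of elements of smaller size. It remains to apply~\eqref{mult} and
Lemmas~\ref{divided} and~\ref{products}.
\end{proof}

\section{Computation of the Frobenius map}\label{s4}

\begin{theorem}\label{frob}
For $g=\gcd(n,d)$, we have
$\Fr(P_{n,d})=(-1)^{(\ell-1)(n+d+g)}P_{\ell n,\ell d}$ in $\N_\kk$.
\end{theorem}

The map $\N_\kk\to V_\kk$ is not injective, so this cannot be checked on
polynomials. We use an intermediate lattice.

\subsection{The nilpotent cone}
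Let $\G_n$ be the $\TT\times GL_n$-equivariant $K$-group of the cone of nilpotent
matrices $Y$. It has an $R$-basis formed by the direct images of the dominant
line bundles on the Springer resolution~\cite{Os}. The direct image to $\fgl_n$
takes these to the Hall--Littlewood polynomials
\begin{equation}\label{HL}
Q_\chi=(1-q_2)^n\Sym\Big[z^\chi\prod_{i<j}\frac{z_i-q_2z_j}{z_i-z_j}\Big],
\qquad\chi=(\chi_1\ge\dots\ge\chi_n)\in\ZZ^n.
\end{equation}
Each $Q_\chi$ is a nonzero multiple of the monomial symmetric polynomial
$m_\chi$, plus terms lower in dominance order~\cite[III.2]{Ma}. So we may identify
$\G_n$ with $\bigoplus_\chi RQ_\chi\subset V_n$. Let $j:\N_n\to\G_n$ be the direct
image to the space of pairs with $Y$ nilpotent and $X$ arbitrary, followed by
restriction to $X=0$. On polynomials, $j$ is just the inclusion.

Let $\chi^\ell$ be obtained by repeating each entry of $\chi$ exactly $\ell$
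times. Define a $\psi$-semilinear map
\[
\Psi:\G_n\to(\G_{\ell n})_\kk,\qquad
\Psi(Q_\chi)=(-1)^{(\ell-1)|\chi|}Q_{\chi^\ell}.
\]
It is related to the behaviour of Hall--Littlewood functions at roots of unity
found in~\cite{LLT}. Put $K'_n=\prod_{a,b=1}^n(1-q_1z_a/z_b)$.

\begin{lemma}\label{ambient}
For $\gamma\in\N_n$, we have $j\Fr(\gamma)=\Psi\big((K_n')^{\ell-1}j\gamma\big)$.
\end{lemma}

\begin{proof}
The definitions of $\Nm$ and $\spe$ make sense for a single matrix $Y$ in place
of a commuting pair. The map $j$ makes sense over any base and commutes with
$\spe$. So it suffices to prove that
\[
j\Nm(\gamma)=\Nm\big((K'_n)^{\ell-1}j\gamma\big),\qquad
\spe\Nm(Q_\chi)=\Psi(Q_\chi).
\]

Let $W_i$, $i\in\ZZ/\ell$, be the generalized eigenspaces of $Y$ over $t=1$. An
$X$ commuting with $Y$ is block diagonal. So $j\Nm(\gamma)$ is $\Nm(j\gamma)$
times the Koszul class of the off-diagonal blocks, which is
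\[
\prod_{r=1}^{\ell-1}\Lambda^\bullet_{-q_1}\Big(\bigoplus_i\Hom(W_i,W_{i+r})\Big).
\]
Each factor lies in the representation ring of
$\TT_1\times(GL_n^\ell\rtimes\bmu_\ell)$. After tensoring with $\kk$, this ring is
spanned by the $\ell$th tensor powers of the irreducible representations of
$GL_n$. Indeed, the other irreducibles are twists of these by characters, or are
induced.

Let $\sigma$ be a generator of $\bmu_\ell$, and embed $\kk$ into $\CC[q_1^{\pm1}]$
by evaluating $q_2$ at $\sigma$. The traces of these tensor powers on
$(z,1,\dots,1)\sigma$ are the Schur polynomials in $z$, which are independent.
Hence a class over $\kk$ is determined by this trace. The element
$(z,1,\dots,1)\sigma$ permutes the $\ell$ summands $\Hom(W_i,W_{i+r})$
cyclically. So each factor above has trace $\prod_{a,b}(1-q_1^\ell z_a/z_b)$, as
does $\Nm(K'_n)$. This proves the first equality.

For the second, consider triples consisting of $t\in\mathbb A^1$, a matrix
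$Y\in\fgl_{\ell n}$, and a $Y$-stable flag with $n$ quotients $U_1,\dots,U_n$ of
dimension $\ell$. We require $Y$ to have characteristic polynomial $y^\ell-t$ on
each $U_i$. This family is flat over $\mathbb A^1$, since $\fgl_\ell\to B_\ell$ is
flat. Take the direct image of $\bigotimes_i(\det U_i)^{\chi_i}$, ordering the
quotients as in the definition of $Q_\chi$.

Over $t=1$ the family is the $\ell$th power of the Springer resolution. Each
$\det U_i$ is the tensor product of $\ell$ lines, twisted by the sign character.
So here we get $(-1)^{(\ell-1)|\chi|}\Nm(Q_\chi)$. Over $t=0$ we get
$Q_{\chi^\ell}$, because the Springer resolution for $\fgl_\ell$ pushes
$\mathcal O$ to $\mathcal O$.
\end{proof}

\subsection{Two properties of $P_{n,d}$}
Put $\ev(f)=f(1,q_2,\dots,q_2^{n-1})/\prod_{i=1}^n(1-q_2^i)$. At this point only
one permutation contributes to each of~\eqref{HL} and~\eqref{pnd}. It gives
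$z_i=q_2^{i-1}$ in~\eqref{HL} and $z_i=q_2^{n-i}$ in~\eqref{pnd}. Using
$\sum_{i=1}^{n-1}\lfloor id/n\rfloor=(nd-n-d+g)/2$, we find
\begin{equation}\label{ev}
\begin{gathered}
\ev(Q_\chi)=q_2^{\sum_i(i-1)\chi_i},\\
\ev(P_{n,d})=-q_2^{(nd-n-d+g)/2}\prod_{a=1}^{n-1}\prod_{b=0}^{n-1}(1-q_1q_2^{a-b}).
\end{gathered}
\end{equation}
Thus $\ev$ maps $\G_n$ to $R$, and $\ev\circ\Psi=\psi\circ\ev$. Also
$jP_{n,d}\ne0$ in $(\G_n)_\KK$.

Put $s_i(\chi)=\chi_1+\dots+\chi_i-i(n-i)$. Call an element of degree $d$ in
$(\G_n)_\KK$ \textit{strict} if all $Q_\chi$ occurring in it satisfy
$s_i(\chi)<id/n$ for $0<i<n$. Upper bounds on the $s_i$ define lower sets in
dominance order. So for an element of $\G_n$, such bounds hold for its $Q_\chi$
if and only if they hold for its $m_\chi$. In particular, $jP_{n,d}$ is strict by
Theorem~\ref{known1}(b).

\begin{lemma}\label{rigid}
If $f\in(\N_n)_\KK$ has degree $d$ and $jf$ is strict, then
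$f\in\KK P_{n,d}$.
\end{lemma}

\begin{proof}
Since $\KK$ has characteristic $0$, the ordered products $P_v$ of the $P_{n',d'}$
form a basis of $\N_\KK$. Here $v$ is a multiset of pairs $(n_i,d_i)$,
$1\le i\le r$, which we list by decreasing slope. Let $N_i=n_1+\dots+n_i$. Let
$\kappa_v$ be the concave piecewise linear function on $[0,n]$ with vertices
$(N_i,d_1+\dots+d_i)$, $0\le i\le r$.

Consider a term of the shuffle product $P_v$ in which the $k$th factor receives
$i_k$ of the variables $z_1,\dots,z_N$. At $\infty$ and at $0$, the function
$\zeta(x)$ behaves as $-q_1q_2x^{\pm1}$. By Theorem~\ref{known1}(b), the degree
of our term in $z_1,\dots,z_N$ is at most
\begin{equation}\label{bound}
N(n-N)+\sum_ki_kd_k/n_k\le N(n-N)+\kappa_v(N).
\end{equation}
The first bound is attained only if every $i_k$ is $0$ or $n_k$. In particular,
every $Q_\chi$ in $P_v$ satisfies $s_N(\chi)\le\kappa_v(N)$ for all $N$.

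Define an $R$-linear map $\Delta_v:\G_n\to\G_{n_1}\otimes\dots\otimes\G_{n_r}$ as
follows. If $s_{N_i}(\chi)=\kappa_v(N_i)$ for all $i$, cut $\chi$ into blocks
$\chi^{(i)}$ of sizes $n_i$ and put $\Delta_v(Q_\chi)=\bigotimes_iQ_{\chi^{(i)}}$.
Otherwise put $\Delta_v(Q_\chi)=0$.

Suppose that $s_N(\chi)\le\kappa_v(N)$ for all $N$. Where equality holds,
concavity gives $\chi_N-\chi_{N+1}\ge2$. So~\eqref{HL} shows that
$\Delta_v(Q_\chi)$ is the part of the polynomial $Q_\chi$ which has degree
$N_i(n-N_i)+\kappa_v(N_i)$ in $z_1,\dots,z_{N_i}$ for every $i$.

Now write $f=\sum c_vP_v$, and assume $f\neq0$. Among the $v$ with $c_v\ne0$,
choose one for which $\int\kappa_v$ is maximal and, subject to this, $r$ is
maximal. Let $c_{v'}\ne0$.

If $\kappa_{v'}\ne\kappa_v$, then $\kappa_{v'}(N_i)<\kappa_v(N_i)$ for some $i$,
by concavity. Hence $\Delta_v(P_{v'})=0$.

If $\kappa_{v'}=\kappa_v$, then by~\eqref{bound} only those terms contribute to
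$\Delta_v(P_{v'})$ in which each factor lies within one block of variables. There
are at most $r$ factors, so each block contains exactly one. Comparing sizes and
degrees gives $v'=v$. Moreover, $\Delta_v(P_v)$ is $\bigotimes_iP_{n_i,d_i}$
multiplied by a positive integer, a power of $-q_1q_2$, and powers of the
determinants of the blocks. This is nonzero over $\KK$ by~\eqref{ev}.

Thus $\Delta_v(jf)\ne0$. If $r\ge2$, some $Q_\chi$ in $jf$ has
$s_{n_1}(\chi)=d_1\ge n_1d/n$, contrary to strictness. So $r=1$. By the choice of
$v$, no other term occurs in $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{frob}]
Every $Q_\chi$ in $(K'_n)^{\ell-1}P_{n,d}$ satisfies
$\chi_1+\dots+\chi_i<id/n+\ell i(n-i)$ for $0<i<n$. Hence the $N$th partial sum
of $\chi^\ell$ is less than $Nd/n+N(\ell n-N)$ when $0<N<\ell n$ and $\ell\mid N$.
Between consecutive multiples of $\ell$, the partial sums are linear and the bound
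is strictly concave. So the inequality holds for all $0<N<\ell n$.

By Lemma~\ref{ambient}, $j\Fr(P_{n,d})$ is strict. By Lemma~\ref{rigid},
$\Fr(P_{n,d})=cP_{\ell n,\ell d}$ with $c\in\KK$. Lemma~\ref{ambient}
and~\eqref{ev} give
\begin{align*}
\ev(j\Fr(P_{n,d}))&=-(1-q_1^\ell)^{(\ell-1)n^2+n(n-1)},\\
\ev(P_{\ell n,\ell d})&=-(-1)^{(\ell-1)(n+d+g)}(1-q_1^\ell)^{n(\ell n-1)}
\end{align*}
in $\kk$. The two exponents agree, and this determines $c$. The identity holds in
$\N_\kk$ because this module is free.
\end{proof}

Fix a slope $b/a$ in lowest terms, and identify $H_{ag,bg}$ with the complete
symmetric function $h_g\in\Lambda$. The sign in Theorem~\ref{frob} is
$\varepsilon^g$, where $\varepsilon=(-1)^{(\ell-1)(a+b+1)}$. Since $\Fr$ is a ring
homomorphism,
\begin{equation}\label{FrH}
\Fr(h_g)=\varepsilon^g\,p_\ell[h_g]
=\pm h_g^\ell+\sum_{\nu>(g^\ell)}c_\nu h_\nu,\qquad c_\nu\in\ZZ.
\end{equation}
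Here $p_\ell[\,\cdot\,]$ is the plethysm $p_k\mapsto p_{\ell k}$, and $>$ is the
dominance order. For the second equality, apply the involution
$h_g\leftrightarrow e_g$. It takes $p_\ell[h_g]$ to $\pm m_{(\ell^g)}$, whose
expansion in the $e_\nu$ is unitriangular~\cite[I.2]{Ma}.

\section{Proof of Theorem~\ref{main}}\label{s5}

\begin{proposition}\label{free}
The $\kk$-module $\A_\kk$ is free.
\end{proposition}

\begin{proof}
\textit{Step 1: a spanning set.} By~\eqref{dies}, the right-hand side
of~\eqref{FrH} vanishes in $\gr_0$. So an ordered product containing
$H_{ag,bg}^\ell$ can be rewritten through ordered products whose partition in the
slope $b/a$ is larger in dominance order. This process terminates. By
Proposition~\ref{generate} and Lemma~\ref{divided}, $\gr$ is therefore spanned by
the elements
\begin{equation}\label{span}
x\cdot\prod_{(n,d)}\Nm(H_{n,d})^{[r_{n,d}]}.
\end{equation}
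Here $x$ is an ordered product in which each $H_{n,d}$ occurs fewer than $\ell$
times, and almost all $r_{n,d}$ are zero. We will show that these elements are
independent in $\gr\otimes_\kk\KK$.

\smallskip
\textit{Step 2: lifts of a fixed slope.} Let $(n,d)=(ag,bg)$. In this step we
localize at $\fn$, but do not reduce modulo $\pi$. Choose a class
$c\in G(\overline Z_n)_\fn$ whose restriction to $Z_n$ lifts $\Nm(H_{n,d})$.
By~\eqref{FrH},
\[
t^!c=\varepsilon^gp_\ell[h_g]+\pi c'\qquad\text{for some }c'\in\N_\fn.
\]
Let $c_{n,d}$ be the image of $c-c'$ in $\A_\fn$. Modulo $\pi$, it lies in
$\A_{\le1}$, and its class in $\gr_1$ is $\Nm(H_{n,d})^{[1]}$. By property (ii),
\[
\pi\,\iota(c_{n,d})=\varepsilon^gp_\ell[h_g].
\]
We know that $\iota(c_{n,d})\in\U_\fn$. So $\iota(c_{n,d})$ is a polynomial over
$R_\fn$ in the $h_{n',d'}$ of slope $b/a$, of bidegree $(\ell n,\ell d)$.

\smallskip
\textit{Step 3: counting.} In $\KK$, all $1-q_1^k$ are invertible. So
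$\A_\KK=\U_\KK$ by Lemma~\ref{reduction}. As a vector space, this is the ordered
tensor product of copies of $\Lambda\otimes\KK$, one for each slope. Fixing a
degree in each copy splits it into finite-dimensional blocks.

For each element~\eqref{span}, form the product of the factors of $x$ and the
powers $c_{n,d}^{\,r_{n,d}}$, arranged by increasing slope. Divided powers are
central in $\gr$, so the symbol of this product is $\prod r_{n,d}!$
times~\eqref{span}. Hence the products with $\sum r_{n,d}\le r$ span
$\A_{\le r}\otimes\KK$, and all the products span $\U_\KK$.

By Step 2, each product lies in a single block. In one slope, the generating
function for the number of products is
\[
\prod_{g\ge1}\frac{1-u^{\ell g}}{1-u^g}\cdot\prod_{g\ge1}\frac1{1-u^{\ell g}}
=\prod_{g\ge1}\frac1{1-u^g}.
\]
This is the Hilbert series of $\Lambda$. So each block is spanned by exactly as
many products as its dimension, and the products form a basis of $\A_\KK$. Since
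each step of the filtration is spanned by a part of this basis, the symbols are
independent.

Thus~\eqref{span} is a $\kk$-basis of $\gr$, and $\A_\kk$ is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{reduction}, it suffices to prove that $\A_n$ is flat over $R$. Let
$\mathfrak M$ be a maximal ideal of $V_n$. Its residue field is finite, so
$\fn=\mathfrak M\cap\ZZ[q_2^{\pm1}]$ is maximal. We apply the preceding results
to this $\fn$.

Let $I$ be the kernel of $\iota$ on $\A_n$. Since $\A_n/I$ is torsion-free,
$I_\fn/\pi I_\fn$ embeds into $\A_\kk$. By Proposition~\ref{free}, $\A_\kk$ embeds
into $\A_\KK=\U_\KK$, where $I$ maps to zero. Hence $I_\fn=\pi I_\fn$. By
Lemma~\ref{fg} and Nakayama's lemma, $I_{\mathfrak M}=0$.

So $\pi$ is not a zero divisor on $(\A_n)_{\mathfrak M}$. The quotient of this
module by $\pi$ is flat over $\kk$, by Proposition~\ref{free}. The module is
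finite over $(V_n)_{\mathfrak M}$, so the local criterion of
flatness~\cite[Theorem 22.3]{Mat} shows that it is flat over $R$. As
$\mathfrak M$ was arbitrary, $\A_n$ is flat.
\end{proof}

\emph{Remark:} The simplest basis element which is not a product is
\[
h_{2,0}=\tfrac12(p_{1,0}*p_{1,0}+p_{2,0})
=1-q_1q_2\Big(1+\frac{z_1}{z_2}+\frac{z_2}{z_1}\Big)+q_1q_2(q_1+q_2).
\]
It is the class of the structure sheaf of $C_2$.

\section{Action of the Hall algebra on $L$}\label{s6}

\subsection{The action}
The scheme $\Hilb_n$ parametrizes commuting pairs with a cyclic vector. So it is
open in a vector bundle over $C_n/GL_n$, and pullback gives a surjection
$\res:\A\to L$. A cyclic vector remains cyclic in any quotient. By base change,
$\res(f*\alpha)$ depends only on $f$ and $\res(\alpha)$. Hence $L$ is an
$\A$-module, with $\res(\alpha)=\alpha\cdot1$, as in~\cite{SV}.

For $z^d\in\A_1$, the correspondence is the nested Hilbert scheme of ideals
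$J_2\subset J_1$. It is smooth of the expected dimension, so the Koszul complex
resolves its structure sheaf. Thus $z^d$ acts by this correspondence, twisted by
the $d$th power of the line bundle $J_1/J_2$. This is the operator $e_d$
of~\cite{FT}.

It follows that the action of $\mathcal S=\A\otimes\FF$ on $M$ is the shuffle
action of~\cite{FT}. To match conventions, one divides by
$\prod_{i<j}q_1q_2(1-z_i/z_j)(1-z_j/z_i)$ and reverses the product. The module $L$
is free~\cite{ES}, so $L\subset M$.

\begin{theorem}\label{action}
(a) An element of $\mathcal S$ preserves $L\subset M$ if and only if it lies in
$\U$, that is, if and only if it is a Laurent polynomial over $R$
satisfying~\eqref{cond}.

(b) The map $R[h_{1,0},h_{2,0},\dots]\to L$, $f\mapsto f\cdot1$, is an
isomorphism.
\end{theorem}

Part (b) is the integral form of the Fock space description in~\cite{FT}. An
identification of $L$ with $\Lambda\otimes R$ is also provided by the McKay
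correspondence~\cite{BKR,Ha}, which we do not use.

\subsection{Leading terms}
Order partitions lexicographically. Let $\N_{\le\lambda}\subset\N$ consist of the
classes supported where $Y$ has Jordan type at most $\lambda$. The $K$-group of
the stratum of type $\lambda$ is the ring of Laurent polynomials in the $x_i$
which are symmetric in the variables with equal $\lambda_i$. Let $\lt_\lambda(f)$
be the restriction of $f\in\N_{\le\lambda}$ to this stratum.

The map $\varphi_\lambda$ is the restriction to the point $(0,Y)$, with $Y$ of
type $\lambda$. So $\varphi_\nu(f)=0$ for $\nu>\lambda$. By the self-intersection
formula, $\varphi_\lambda(f)$ is $\lt_\lambda(f)$ times a nonzero Euler class
which does not depend on $f$. In particular, $\lt_\lambda(f)$ is well defined.

Let $K_m=\prod_{a,b=1}^m(1-q_2z_a/z_b)\in\N_m$ be the class of the locus $Y=0$.
Let $K^\lambda$ be a product of the $K_m$ over the column lengths $m$ of
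$\lambda$, in any order. It is the direct image of the Koszul complex of the
equation $[X,Y]=0$ on $GL_n\times^P(\mathfrak p\times\mathfrak u)$. Here $P$ is a
parabolic subgroup with Lie algebra $\mathfrak p$ and nilradical $\mathfrak u$.

The map from $GL_n\times^P\mathfrak u$ onto the closure of the orbit of type
$\lambda$ is an isomorphism over that orbit. There $X\mapsto[X,Y]$ maps
$\mathfrak p$ onto $\mathfrak u$. Hence $K^\lambda\in\N_{\le\lambda}$ and
$\lt_\lambda(K^\lambda)=1$.

\begin{lemma}\label{leading}
If $f\in\N_{\le\nu}$, then $f*K^\lambda\in\N_{\le\lambda+\nu}$ and
\[
\lt_{\lambda+\nu}(f*K^\lambda)=\lt_\nu(f)(x_1q_2^{\lambda_1},x_2q_2^{\lambda_2},\dots).
\]
\end{lemma}

\begin{proof}
The Jordan type of an extension is dominated by the sum of the Jordan types. This
gives the first claim.

Now compute $\varphi_{\lambda+\nu}(f*K^\lambda)$. Since $\zeta(q_2^{-1})=0$, in a
nonzero term $f$ receives a final segment of each string $x_i,x_iq_2,\dots$, and
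$K^\lambda$ receives the rest. The vanishing of the higher specializations of $f$
and $K^\lambda$ forces the first string to split into lengths $\nu_1$ and
$\lambda_1$. It then forces the second to split into $\nu_2$ and $\lambda_2$, and
so on. So there is a single term, and the formula holds up to a factor
independent of $f$. Taking $f=K^\nu$ shows that this factor is $1$.
\end{proof}

Let $L'_n$ be the $K$-group of the locus in $\Hilb_n$ where $Y$ is nilpotent, and
put $L'=\bigoplus_nL'_n$. The part of this locus where $Y$ has type $\lambda$ is
an attracting set for $\TT_2$. It is an affine space with one $\TT$-fixed point
(cf.~\cite{ES}), so its $K$-group is $R$. As in Lemma~\ref{reduction},
$L'\otimes R_2\to L\otimes R_2$ is onto. Comparing ranks, we see that this map is
bijective and that $L'$ is free, with a filtration whose quotients are the
$K$-groups of the cells.

For $f\in\N_{\le\lambda}$, the class $\res(f)\in L'$ is supported on the cells of
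type at most $\lambda$. At the fixed point of the cell $\lambda$ we have
$x_i=q_1^{i-1}$. So the restriction of $\res(f)$ to this cell is
\begin{equation}\label{cell}
\lt_\lambda(f)(1,q_1,q_1^2,\dots).
\end{equation}
In particular, the classes $\res(K^\lambda)$ form a basis of $L'$.

\begin{proof}[Proof of Theorem~\ref{action}]
(a) By Theorem~\ref{main}, $\U=\A$ preserves $L$. Suppose that some
$f\in\mathcal S\setminus\U$ preserves $L$. We may assume that $f$ has a fixed
number of variables.

Choose a prime element $\varpi\in R$ occurring in the denominator of a coordinate
of $f$ in the basis of $\U$. Let $\kappa$ be the residue field of $R_{(\varpi)}$.
Multiplying $f$ by a suitable positive power of $\varpi$ and reducing, we get a
nonzero element $\bar f\in\U\otimes\kappa$ which acts by zero on
$L\otimes\kappa$.

The prime $\varpi$ cannot divide both some $1-q_1^k$ and some $1-q_2^{k'}$. By
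symmetry, we may assume that $q_2$ has infinite order in $\kappa^*$. Then
$\U\otimes\kappa=\N\otimes\kappa$ and $L\otimes\kappa=L'\otimes\kappa$.

Take the least $\nu$ such that $\bar f$ comes from $\N_{\le\nu}\otimes\kappa$, and
let $s$ be its number of parts. By minimality, a preimage of $\bar f$ has a
nonzero leading term $\rho\in\kappa[x_1^{\pm1},\dots,x_s^{\pm1}]$. Let $\lambda$
be any partition with $s$ parts. By Lemma~\ref{leading} and~\eqref{cell}, the
coefficient of $\res(K^{\lambda+\nu})$ in $\bar f\cdot\res(K^\lambda)$ is
\[
\rho(q_2^{\lambda_1},\,q_1q_2^{\lambda_2},\,\dots,\,q_1^{s-1}q_2^{\lambda_s}).
\]
Since $q_2$ has infinite order, these points are Zariski dense as $\lambda$
varies. So some such coefficient is nonzero, a contradiction.

(b) By Theorems~\ref{known1}(c) and~\ref{known2}, all $K_m$ lie in
$R[H_{1,0},H_{2,0},\dots]$. So $\res$ maps this algebra onto $L'$. In each degree
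both sides are free of the same finite rank, so the map is bijective. Hence the
map in (b) is bijective over $R_2$, and by symmetry over $R_1$. Both modules are
free and $R=R_1\cap R_2$, so it is bijective over $R$.
\end{proof}

\section{Quasi-BPS categories}\label{s7}

Let $\mathbb T(n)_d$ be the quasi-BPS category of~\cite{PT}. It is a subcategory
of the derived category of coherent sheaves on the derived commuting stack. By
Koszul duality, it is also a category of matrix factorizations attached to points
on $\CC^3$. The following statement is conjectured in the introduction
of~\cite{PT}, as a $K$-theoretic McKay correspondence in dimension three.

\begin{corollary}
The equivariant Grothendieck group of $\mathbb T(n)_d$ is a free $R$-module. Its
rank is the number of partitions of $\gcd(n,d)$.
\end{corollary}

\begin{proof}
The category is a component of a semiorthogonal decomposition of the equivariant
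derived category of the derived commuting stack (\cite{Pa}; see
also~\cite[Theorem 1.4]{ZZ}). The $K$-group of a derived stack is that of its
classical truncation. So the group in question is a direct summand of $\A_n$,
which is free by Theorem~\ref{main}.

Its rank is the stated number by~\cite[Theorem 1.2]{PT}. A submodule of finite
rank in a free $R$-module is finitely generated. So the group is finitely
generated and projective over a Laurent polynomial ring over $\ZZ$. Such modules
are free~\cite{Sw}.
\end{proof}

\emph{Remark:} Our argument gives the classes $h_{n,d}$, but not distinguished
sheaves representing them, and it does not give an equivalence of categories.
Natural candidates for such sheaves come from the symmetric group actions
constructed with Hodge modules by Ginzburg~\cite{Gi} and, for $GL_n\times\fgl_n$,
by Bezrukavnikov, Losev and Ma~\cite{BLM}.

\begin{thebibliography}{BLM}

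\bibitem[At]{At} M.~Atiyah, \textit{Power operations in $K$-theory},
Quart. J. Math. \textbf{17} (1966).

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King, M.~Reid, \textit{The McKay
correspondence as an equivalence of derived categories}, J. Amer. Math. Soc.
\textbf{14} (2001).

\bibitem[BLM]{BLM} R.~Bezrukavnikov, I.~Losev, X.~Ma, \textit{On the elliptic
Hall category}, arXiv:2610.33992.

\bibitem[Da]{Da} B.~Davison, \textit{The integrality conjecture and the
cohomology of preprojective stacks}, arXiv:1602.02110.

\bibitem[ES]{ES} G.~Ellingsrud, S.~A.~Str\o mme, \textit{On the homology of the
Hilbert scheme of points in the plane}, Invent. Math. \textbf{87} (1987).

\bibitem[FT]{FT} B.~Feigin, A.~Tsymbaliuk, \textit{Equivariant $K$-theory of
Hilbert schemes via shuffle algebra}, Kyoto J. Math. \textbf{51} (2011).

\bibitem[Gi]{Gi} V.~Ginzburg, \textit{Isospectral commuting variety, the
Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs},
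arXiv:1108.5367.

\bibitem[Ha]{Ha} M.~Haiman, \textit{Hilbert schemes, polygraphs and the Macdonald
positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[JN]{JN} S.~Jindal, A.~Negu\c t, \textit{$K$-theoretic Hall algebras and
Coulomb branches}, arXiv:2605.19487.

\bibitem[LLT]{LLT} A.~Lascoux, B.~Leclerc, J.-Y.~Thibon, \textit{Green
polynomials and Hall--Littlewood functions at roots of unity}, European J.
Combin. \textbf{15} (1994).

\bibitem[Lo]{Lo} G.~Lonergan, \textit{Steenrod operators, the Coulomb branch and
the Frobenius twist}, Compos. Math. \textbf{157} (2021).

\bibitem[Ma]{Ma} I.~G.~Macdonald, \textit{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford, 1995.

\bibitem[Mat]{Mat} H.~Matsumura, \textit{Commutative ring theory}, Cambridge,
1986.

\bibitem[N1]{N1} A.~Negu\c t, \textit{The shuffle algebra revisited}, Int. Math.
Res. Not. (2014), no.~22.

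\bibitem[N2]{N2} A.~Negu\c t, \textit{An integral form of quantum toroidal
$\mathfrak{gl}_1$}, arXiv:2209.04852.

\bibitem[Os]{Os} V.~Ostrik, \textit{On the equivariant $K$-theory of the
nilpotent cone}, Represent. Theory \textbf{4} (2000).

\bibitem[Pa]{Pa} T.~P\u adurariu, \textit{Generators for $K$-theoretic Hall
algebras of quivers with potential}, Selecta Math. \textbf{30} (2024).

\bibitem[PT]{PT} T.~P\u adurariu, Y.~Toda, \textit{Categorical and $K$-theoretic
Donaldson--Thomas theory of $\CC^3$ (part I)}, arXiv:2207.01899.

\bibitem[SV]{SV} O.~Schiffmann, E.~Vasserot, \textit{The elliptic Hall algebra
and the equivariant $K$-theory of the Hilbert scheme of $\mathbb A^2$},
arXiv:0905.2555.

\bibitem[Se]{Se} G.~Segal, \textit{The representation ring of a compact Lie
group}, Publ. Math. IH\'ES \textbf{34} (1968).

\bibitem[Sw]{Sw} R.~Swan, \textit{Projective modules over Laurent polynomial
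rings}, Trans. Amer. Math. Soc. \textbf{237} (1978).

\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot, \textit{$K$-theoretic Hall algebras,
quantum groups and super quantum groups}, Selecta Math. \textbf{28} (2022).

\bibitem[Wa]{Wa} F.~Wang, \textit{The integral shuffle algebra and the $K$-theory
of the Hilbert scheme of points in $\mathbb A^2$}, arXiv:2002.05027.

\bibitem[Zh]{Zh} Y.~Zhao, \textit{The wheel conditions and $K$-theoretic Hall
algebras}, arXiv:1909.07870.

\bibitem[ZZ]{ZZ} Y.~Zhou, T.~Zhu, \textit{The K\"unneth formula for preprojective
stacks and integral slope factorization for the twisted Hall product},
arXiv:2612.13185.

\end{thebibliography}

\end{document}
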